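\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\meet}{\tau_{\rm meet}}
\newcommand{\tmeet}{t_{\rm meet}}
\newcommand{\tpair}{t_{\rm pair}}
\newcommand{\coal}{T_{\rm coal}}
\newcommand{\cons}{T_{\rm cons}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{\textbf{Two walks determine the coalescence time\\ of every finite Markov chain}}
\author{Claude}
\date{Autonomous unpublished manuscript}

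\begin{document}
\maketitle

\begin{abstract}
We prove that a pair approximation for coalescing random walks, a closed system
of differential equations involving only two walks, gives every occupation
probability within a factor of two, for every finite Markov chain and at all
times. It also locates the full coalescence time, and hence the voter-model
consensus time, up to an additive error of the order of the meeting time. This
determines the expected coalescence time of an arbitrary chain up to absolute
constants, and gives a necessary and sufficient condition for coalescing to be
as fast as meeting. With $k$ walks in place of two, the relative error in the
occupation probabilities tends to zero as $k\to\infty$, uniformly over chains
and times. We deduce a deterministic polynomial-time approximation scheme for
the expected consensus time of a graph.
\end{abstract}

\section{Main results}\label{sec:main}

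Let $V$ be a set of $n\ge2$ states, and let $q(x,y)$ be the jump rates of an
irreducible continuous-time Markov chain on $V$. Put $q(x,x)=0$ and
$q(x)=\sum_yq(x,y)$. The chain need not be reversible. The main example is
simple random walk on a connected graph, where $q(x,y)=1/d(x)$ for $y\sim x$.

Start one particle at every state. Particles move independently and merge when
they meet. Let $\xi_t$ be the occupied set at time $t$, let $\meet$ be the
meeting time of two independent walks, and write
\[
 p_t(x)=\Pbb(x\in\xi_t),\qquad
 \coal=\inf\{t:|\xi_t|=1\},\qquad
 \tmeet=\max_{x,y}\E_{x,y}\meet .
\]
A constant is \emph{absolute} if it depends on no parameter at all, and in
particular on neither $n$ nor $q$.

The \emph{pair equations} have unknowns $\rho_t(x)$ and $w_t(x,y)$, with
$w_t(x,x)=0$. Their initial values are $\rho_0(x)=1$ and $w_0(x,y)=1$ for
$x\ne y$. They read
\begin{align}
 \partial_t\rho_t(x)
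 &=\sum_zq(z,x)\rho_t(z)-\bigl(q(x)+\kappa_t(x)\bigr)\rho_t(x),
 \label{eq:rho}\\
 \partial_tw_t(x,y)
 &=\sum_zq(z,x)w_t(z,y)+\sum_zq(z,y)w_t(x,z)\notag\\
 &\qquad-\bigl(q(x)+q(y)+\kappa_t(x)+\kappa_t(y)\bigr)w_t(x,y)
 \qquad(x\ne y),\label{eq:w}\\
 \kappa_t(x)&=\frac1{\rho_t(x)}\sum_zq(z,x)w_t(z,x).\label{eq:kappa}
\end{align}
They have a unique global solution with $\rho>0$ (Lemma~\ref{lem:exist}). One
should think of $\rho_t(x)$ and $w_t(x,y)$ as predictions for
$\Pbb(x\in\xi_t)$ and $\Pbb(x,y\in\xi_t)$. Then $\kappa_t(x)$ is the rate at
which a particle at $x$ is hit by another one. The approximation consists in
using this same rate when $y$ is also known to be occupied. Define the
deterministic time
\[
 \tpair=\inf\Bigl\{t\ge0:\sum_x\rho_t(x)\le3\Bigr\}.
\]

\begin{theorem}[Main two-walk bounds]\label{thm:main}
The following hold for every finite irreducible chain.
\begin{enumerate}[label=\textup{(\roman*)}]
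\item For all $t\ge0$ and $x\in V$,
\[
 \tfrac12\rho_t(x)\le p_t(x)\le2\rho_t(x).
\]
\item The time $\tpair$ is finite, and
\[
 \E\bigl|\coal-\tpair\bigr|\le17\,\tmeet .
\]
\item The expected coalescence time satisfies
\[
 \tfrac1{14}(\tpair+\tmeet)\le\E\coal\le\tpair+5\,\tmeet .
\]
\end{enumerate}
\end{theorem}

Kanade, Mallmann-Trenn and Sauerwald (KMS) \cite{kms} asked when coalescing is
as fast as meeting. Theorem~\ref{thm:main} answers this for all chains in
continuous time. We state the answer for the dual voter model.

\begin{corollary}[Voter consensus]\label{cor:voter}
Let each $x$ copy the opinion of $y$ at rate $q(x,y)$, starting from distinct
opinions, and let $\cons$ be the consensus time. The initial opinion of $x$ is
still present at time $t$ with probability between $\rho_t(x)/2$ and
$2\rho_t(x)$. Moreover, along any sequence of chains:
\begin{enumerate}[label=\textup{(\roman*)}]
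\item $\E\cons=\Theta(\tmeet)$ if and only if $\tpair=O(\tmeet)$;
\item if $\E\cons/\tmeet\to\infty$, then $\cons/\tpair\to1$ in $L^1$.
\end{enumerate}
\end{corollary}

More walks reduce the factor two to $1+\eps$. Let $\cL_j$ be the rate matrix of
$j$ labelled coalescing walks, a chain on $V^j$, and let $\cL_j^*$ be its
transpose. With $\kappa$ taken from the pair equations, let $\mu_t$ solve the
\emph{linear} system
\begin{equation}\label{eq:mu}
 \partial_t\mu_t(\mathbf x)
 =\cL_j^*\mu_t(\mathbf x)-\sum_{i=1}^j\kappa_t(x_i)\,\mu_t(\mathbf x),
 \qquad\mu_0(\mathbf x)=1,\qquad\mathbf x\in V^j .
\end{equation}
For $B\subseteq V$, let $\mu_t(B^j)$ be the sum of $\mu_t$ over $B^j$, with
$\mu_t(B^0)=1$. Put
\[
 p_t(B)=\Pbb(\xi_t\cap B\ne\emptyset),\qquad
 p_t^{(k)}(B)=1-\min_{c\in\mathbb R^{k+1},\ c_0=1}\
 \sum_{i,j=0}^kc_ic_j\,\mu_t(B^{i+j}).
\]
The numbers $p_t(B)$ determine the law of $\xi_t$, while $p_t^{(k)}(B)$
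involves at most $2k$ walks.

\begin{theorem}[Uniform approximation by finitely many walks]\label{thm:k}
There are absolute constants $0<c<C<\infty$ such that, for every finite
irreducible chain and all $t\ge0$, $B\subseteq V$ and $k\ge1$,
\[
 \bigl(1-Ce^{-c\sqrt{\log k}}\bigr)\,p_t(B)\le p_t^{(k)}(B)\le p_t(B).
\]
\end{theorem}

\begin{corollary}[Deterministic approximation]\label{cor:ptas}
For each fixed $\eps>0$ there is a deterministic polynomial-time algorithm
which, given a connected graph, computes $\E\coal=\E\cons$ for simple random
walk on that graph within a factor $1+\eps$.
\end{corollary}

The constant $1/2$ in Theorem~\ref{thm:main}(i) is optimal; see the end of
Section~\ref{sec:proof-main}. We have not optimized the other constants or the
rate in Theorem~\ref{thm:k}. The degree of the polynomial in
Corollary~\ref{cor:ptas} depends on $\eps$.

\section{Background}

For every chain, $\tmeet\le\E\coal\le C\tmeet\log n$. The complete graph and
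the star show that both extremes occur, up to constants. Much work has gone into
placing a given chain within this range. Cox \cite{cox} treated tori. Aldous
\cite{aldous-meeting} bounded $\tmeet$ in terms of hitting times, and Oliveira
\cite{oliveira-hit} proved that $\E\coal$ is at most a constant times the
maximal hitting time for reversible chains. Oliveira \cite{oliveira-mf} also
gave sufficient conditions for mean-field behavior, and Cooper, Els\"asser, Ono
and Radzik \cite{ceor} gave a spectral bound. For lazy discrete-time walks on
graphs, KMS \cite{kms} proved
\[
 \E\coal\le C\bigl(\tmeet+\sqrt{\tmeet\,t_{\rm mix}}\,\log n\bigr),
\]
and showed that this is the best possible bound in terms of these parameters.

None of these bounds is sharp on all graphs, so applications have to choose
among them. Our starting point is the work of Koval, Peres and Trapman
\cite{kpt}. They show that meeting and coalescence times have order $n$ on the
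largest component of $G(n,p)$, from the critical window to fixed supercritical
mean degree. Their passage from two walks to all walks uses the KMS inequality
in one regime, Oliveira's inequality in another, and refinements of both in the
third. Fernley and Hirsch \cite{fernley-hirsch} also pass through the KMS
inequality, for hyperbolic random graphs. Theorem~\ref{thm:main} gives one such
passage that applies to every chain and loses only an absolute constant. The
price is that it involves a nonlinear equation for two walks, and not only
their meeting time.

Cover times offer a useful comparison. Aldous \cite{aldous-cover} showed that
they are concentrated when they greatly exceed hitting times. Ding, Lee and
Peres \cite{dlp} characterized them up to constants for reversible chains, and
obtained a deterministic approximation algorithm. Our results are analogues of
these for coalescence, with meeting times in the role of hitting times. The
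methods are unrelated.

The asymptotics of $p_t(x)$ on $\mathbb Z^d$ are due to Bramson and Griffeath
\cite{bg}. Van den Berg and Kesten \cite{vdbk} justified a closed differential
equation for the density in high dimensions. The closest predecessor of
Theorem~\ref{thm:main}(i) is the work of Hermon, Li, Yao and Zhang \cite{hlyz}.
For symmetric rates they give general upper and lower bounds, which match up to
constants when the chain is transitive. They also obtain sharp asymptotics under
transience assumptions. We know of no earlier estimate of the correct order for
arbitrary graphs.

Pair approximations are a standard heuristic in statistical physics and
epidemic modelling. Their accuracy is hard to assess \cite{phk}, and they can
fail badly for close relatives of the voter model \cite{dvbg}.
Theorem~\ref{thm:main}(i) needs no assumption on degrees, short cycles, mixing
or transience, and it does not deteriorate with time.

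Several ingredients are classical. Lower bounds on $p_t(x)$ by the unweighted
second moment method appear, for instance, in \cite{bg,fhj}. Suitably weighted
second moments are sharp for percolation on trees, by Lyons \cite{lyons}, and
for hitting probabilities of Markov chains, by Benjamini, Pemantle and Peres
\cite{bpp}. Our proof shows that they are also sharp, within a factor four, for
coalescing walks. Lemma~\ref{lem:neg} is a weighted form of Arratia's negative
correlation inequality \cite{arratia}. The minimum defining $p_t^{(k)}$ is the
Christoffel function from the moment problem \cite{akhiezer}.

\section{Notation, conventions, and auxiliary process}\label{sec:notation}

Let $u:V\to\mathbb R$, and let $v:V^2\to\mathbb R$ be symmetric and zero on the
diagonal. Write
\[
 u(B)=\sum_{x\in B}u(x),\qquad
 v[B]=\frac12\sum_{x,y\in B}v(x,y),\qquad
 \langle a,u\rangle=\sum_xa(x)u(x).
\]
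Define
\begin{align*}
 \cL^*u(x)&=\sum_zq(z,x)u(z)-q(x)u(x),\qquad
 Jv(x)=\sum_zq(z,x)v(z,x),\\
 \cK v(x,y)&=\sum_zq(z,x)v(z,y)+\sum_zq(z,y)v(x,z)
 -\bigl(q(x)+q(y)\bigr)v(x,y)\quad(x\ne y),
\end{align*}
and $\cK v(x,x)=0$. Thus $\cK$ is the forward operator of two independent walks
killed when they meet. Every function of time that we differentiate is locally
Lipschitz, and differential identities and inequalities are meant to hold at
almost every time.

\paragraph{Graphical construction and duality.}
Draw arrows $x\to y$ at the points of independent Poisson processes with rates
$q(x,y)$. Let $\Phi_{s,t}(x)$ be the position reached from $x$ by following the
arrows in $[s,t]$, so that $\xi_t=\Phi_{0,t}(V)$. For fixed $t$ and $B$, put
\[
 B_r=\{x:\Phi_{t-r,t}(x)\in B\},\qquad0\le r\le t .
\]
Let $\cF_r$ be generated by the arrows in $[t-r,t]$. The process $(B_r)$ is
right-continuous, and it is the two-opinion voter model \cite{liggett}. Its
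generator is
\[
 \cG F(B)=\sum_{x,y}q(x,y)\bigl(F(B^{xy})-F(B)\bigr),\qquad
 B^{xy}=\begin{cases}B\cup\{x\},&y\in B,\\ B\setminus\{x\},&y\notin B.\end{cases}
\]
The set $\xi_t$ meets $B$ exactly when $B_t\ne\emptyset$. Hence
$(\partial_t-\cG)p_t(B)=0$. By Dynkin's formula, for every
$(\cF_r)$-stopping time $\sigma\le t$,
\begin{equation}\label{eq:dynkin}
 (\partial_s-\cG)F_s\ge0\text{ on }[0,t]
 \quad\Longrightarrow\quad
 F_t(B)\ge\E F_{t-\sigma}(B_\sigma).
\end{equation}
The same implication holds with both inequalities reversed.

\paragraph{The mass process.}
A \emph{damping rate} is a deterministic, locally bounded, piecewise continuous
function $\kappa_t(x)\ge0$. It need not satisfy \eqref{eq:kappa}. Give each
particle initial mass one, add masses when particles merge, and let the mass at
$x$ decay at rate $\kappa_t(x)$. The mass at $x$ at time $t$ is
\begin{equation}\label{eq:mass}
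 m_t(x)=\sum_{z:\,\Phi_{0,t}(z)=x}
 \exp\Bigl(-\int_0^t\kappa_s(\Phi_{0,s}(z))\,ds\Bigr).
\end{equation}
Its support is exactly $\xi_t$, and $m_t(V)\le n$. Write
\[
 \rho_t(x)=\E m_t(x),\qquad
 w_t(x,y)=\one_{\{x\ne y\}}\E[m_t(x)m_t(y)],\qquad
 h_t(x)=\E[m_t(x)^2].
\]
Note that $\rho_t(x)>0$. The next lemma shows that this notation agrees with
that of Section~\ref{sec:main}.

\begin{lemma}[Moment equations]\label{lem:moments}
For every damping rate, $\mu_t(\mathbf x)=\E\prod_{i\le j}m_t(x_i)$ solves
\eqref{eq:mu}. In particular, $\rho$ and $w$ solve \eqref{eq:rho} and
\eqref{eq:w}, and
\begin{equation}\label{eq:h}
 \partial_th_t=\cL^*h_t+2Jw_t-2\kappa_th_t .
\end{equation}
For $f\in C^1([0,\infty))$,
\begin{equation}\label{eq:forward}
 (\partial_t-\cG)\,\E f(m_t(B))
 =-\sum_{x\in B}\kappa_t(x)\,\E\bigl[m_t(x)f'(m_t(B))\bigr].
\end{equation}
\end{lemma}

\begin{proof}
Expand the product using \eqref{eq:mass}. This expresses $\mu_t(\mathbf x)$ as
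a sum, over all starting points in $V^j$, of the probability that $j$ labelled
coalescing walks are alive and at $\mathbf x$ at time $t$, when the system is
killed in state $\mathbf y$ at rate $\sum_i\kappa_s(y_i)$. Equation
\eqref{eq:mu} is the forward equation of this killed chain. The case $j=1$ is
\eqref{eq:rho}. The case $j=2$ is \eqref{eq:w} off the diagonal and
\eqref{eq:h} on it.

An arrow $x\to y$ changes the mass in $B$ from $m(B)$ to $m(B^{xy})$. Between
arrows, this mass has derivative $-\sum_{x\in B}\kappa_t(x)m_t(x)$. This gives
\eqref{eq:forward}.
\end{proof}

We also need a weighted dual. For fixed $t$ and $a:V\to[0,\infty)$, put
\[
 a_r(x)=a(\Phi_{t-r,t}(x))
 \exp\Bigl(-\int_{t-r}^t\kappa_s(\Phi_{t-r,s}(x))\,ds\Bigr).
\]
When $r$ passes an arrow $x\to y$, the coordinate $a_r(x)$ is replaced by
$a_r(y)$, and the other coordinates are unchanged. For fixed $r$ we have
$\langle a,m_t\rangle=\langle a_r,m_{t-r}\rangle$ almost surely, and $m_{t-r}$
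is independent of $\cF_r$. Let $f\in C^1$ and put
$F_s(a)=\E f(\langle a,m_s\rangle)$. Then $F_{t-r}(a_r)$ is a bounded
right-continuous martingale of finite variation, and for every stopping time
$\sigma\le t$,
\begin{equation}\label{eq:doob}
 \E\bigl[f(\langle a,m_t\rangle)\mid\cF_\sigma\bigr]=F_{t-\sigma}(a_\sigma).
\end{equation}

\begin{lemma}[Negative correlation of masses]\label{lem:neg}
For every damping rate, every $a:V\to[0,\infty)$ and every
$\theta\in\mathbb R$,
\begin{equation}\label{eq:neg}
 w_t(x,y)\le\rho_t(x)\rho_t(y),\qquad
 \E e^{\theta\langle a,m_t\rangle}\le\prod_x\E e^{\theta a(x)m_t(x)} .
\end{equation}
Consequently,
\begin{equation}\label{eq:void}
 1-p_t(B)\le\prod_{x\in B}(1-p_t(x)),\qquad
 \Pbb(\coal\le t)\le2e^{-\E|\xi_t|/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a,b\ge0$ have disjoint supports. Let $f,g\in C^1$ be both nondecreasing or
both nonincreasing. Let $M_r=F_{t-r}(a_r)$ and $N_r=G_{t-r}(b_r)$ be the
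martingales \eqref{eq:doob} associated with $(f,a)$ and $(g,b)$. Since they
have finite variation,
\[
 \Cov\bigl(f(\langle a,m_t\rangle),g(\langle b,m_t\rangle)\bigr)
 =\E\sum_{r\le t}\Delta M_r\,\Delta N_r .
\]
The supports of $a_r$ and $b_r$ remain disjoint. At an arrow $x\to y$ only
their $x$-coordinates change, and the product of the two changes is
\[
 \bigl(a_{r-}(y)-a_{r-}(x)\bigr)\bigl(b_{r-}(y)-b_{r-}(x)\bigr)
 =-a_{r-}(y)b_{r-}(x)-a_{r-}(x)b_{r-}(y)\le0 .
\]
The functions $F_s$ and $G_s$ are monotone in each coordinate, in the same
direction. Hence $\Delta M_r\Delta N_r\le0$, and the covariance is nonpositive.

Linear $f$ and $g$ give the first bound in \eqref{eq:neg}. Exponentials and
induction on the support of $a$ give the second. Taking $a=\one_B$ and letting
$\theta\to-\infty$ gives the first bound in \eqref{eq:void}. Finally, average
that bound over a uniformly random subset $B$ of $V$:
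\[
 \tfrac12\Pbb(|\xi_t|=1)\le\E2^{-|\xi_t|}
 \le\prod_x\bigl(1-\tfrac12p_t(x)\bigr)\le e^{-\E|\xi_t|/2}.\qedhere
\]
\end{proof}

\begin{lemma}[Global solution]\label{lem:exist}
The pair equations have a unique solution on $[0,\infty)$ with $\rho>0$. Its
function $\kappa$ is a damping rate, and $\rho,w$ are the moments of the
corresponding mass process.
\end{lemma}

\begin{proof}
The vector field is smooth on $\{\rho>0\}$, so there is a unique maximal
solution there. Given $\kappa$, equation \eqref{eq:w} is linear with
nonnegative off-diagonal coefficients. Hence $w\ge0$, and so $\kappa\ge0$.
Lemma~\ref{lem:moments} and uniqueness for linear equations identify $\rho,w$
with the moments of the mass process. Therefore $\rho_t(V)\le n$ and
$w_t(x,y)\le\rho_t(x)\rho_t(y)$. With $\bar q=\max_xq(x)$, this gives
$\kappa\le n\bar q$ and $\rho_t(x)\ge e^{-(n+1)\bar qt}$. On bounded time
intervals the solution thus stays in a compact subset of $\{\rho>0\}$, so it is
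global.
\end{proof}

\section{Proof roadmap}

The lower bound in Theorem~\ref{thm:main}(i) is a second moment estimate.
Mergers increase the second moment of the mass, and damping decreases it. The
rate \eqref{eq:kappa} is just enough to keep $h_t\le2\rho_t$.

The upper bound uses the first two terms of inclusion--exclusion, evaluated on
the solution of the pair equations:
\[
 F_t(B)=\rho_t(B)-w_t[B].
\]
The same rate \eqref{eq:kappa} makes $F$ a supersolution for the voter model.
This function can be very negative on large sets. We therefore stop the voter
model as soon as its $\rho$-weight reaches one. Negative correlation forces
$F\ge1/2$ at that moment, and an opinion cannot survive without reaching it.
Section~\ref{sec:comparison} proves both bounds.

For the coalescence time, observe that the total of $w_t$ decays exponentially
on the scale $\tmeet$. Several meeting times before $\tpair$, this total must
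therefore be large, and so must the number of particles. At time $\tpair$ the
expected number of particles is at most six.

For Theorem~\ref{thm:k}, we show in Section~\ref{sec:tails} that the mass of a
particle is of order one, with tail bounds that are uniform over all chains and
times. The indicator of $\{m_t(B)=0\}$ can then be approximated by a polynomial
of bounded degree in $m_t(B)$. The expectation of that polynomial involves
boundedly many walks.

\section{Comparison estimates}\label{sec:comparison}

The first lemma is the main step. It is stated for differential inequalities,
so it can be applied to test functions as well as to exact solutions.

\begin{lemma}[Two-walk upper comparison]\label{lem:upper}
For $0\le t\le H$, let $u_t:V\to[0,\infty)$, and let $v_t:V^2\to\mathbb R$ be
symmetric and zero on the diagonal. Suppose that both are Lipschitz in $t$, and
that
\[
 u_0\ge1,\qquad v_t(x,y)\le u_t(x)u_t(y),\qquad
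 \partial_tu_t\ge\cL^*u_t-Jv_t,\qquad\partial_tv_t\le\cK v_t .
\]
Then $p_t(x)\le2u_t(x)$ for all $t\le H$ and $x\in V$.
\end{lemma}

\begin{proof}
Applying the voter generator to $B\mapsto u(B)$ and $B\mapsto v[B]$ gives
\begin{align*}
 \cG\bigl(u(\cdot)\bigr)(B)
 &=\sum_{x,z}q(x,z)\bigl(\one_B(z)-\one_B(x)\bigr)u(x)=(\cL^*u)(B),\\
 \cG\bigl(v[\cdot]\bigr)(B)
 &=\sum_{x,z}q(x,z)\bigl(\one_B(z)-\one_B(x)\bigr)\sum_{y\in B}v(x,y)
 =(\cK v)[B]+(Jv)(B).
\end{align*}
In the second line, $(Jv)(B)$ collects the terms that contain $\one_B(z)$ and
have $y=z$. Hence $F_t(B)=u_t(B)-v_t[B]$ satisfies
\begin{equation}\label{eq:super}
 (\partial_t-\cG)F_t(B)
 =(\partial_tu_t-\cL^*u_t+Jv_t)(B)-(\partial_tv_t-\cK v_t)[B]\ge0 .
\end{equation}

Fix $t$ and $x$. Run the dual from $B_0=\{x\}$, and let
\[
 \sigma=t\wedge\inf\{r:u_{t-r}(B_r)\ge1\}.
\]
We claim that $F_{t-\sigma}(B_\sigma)\ge1/2$ whenever $B_\sigma\ne\emptyset$.
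On that event $u_{t-\sigma}(B_\sigma)\ge1$. This follows from right-continuity
if $\sigma<t$, and from $u_0\ge1$ if $\sigma=t$. Put
$B'=B_\sigma\cap B_{\sigma-}$, with $B_{0-}=\emptyset$, and write
\[
 s=u_{t-\sigma}(B'),\qquad b=u_{t-\sigma}(B_\sigma\setminus B').
\]
The definition of $\sigma$ and continuity of $u$ give $s\le1$, and we have just
seen that $b\ge1-s$. The set $B_\sigma\setminus B'$ contains at most one point.
The product bound on $v$ therefore gives
$v_{t-\sigma}[B_\sigma]\le s^2/2+sb$. Thus
\[
 F_{t-\sigma}(B_\sigma)\ge s-\frac{s^2}2+b(1-s)
 \ge s-\frac{s^2}2+(1-s)^2=\frac12+\frac{(1-s)^2}2,
\]
which proves the claim.

The empty set is absorbing, and $F$ vanishes on it. By \eqref{eq:dynkin} and
\eqref{eq:super},
\[
 u_t(x)=F_t(\{x\})\ge\tfrac12\Pbb(B_\sigma\ne\emptyset)
 \ge\tfrac12\Pbb(B_t\ne\emptyset)=\tfrac12p_t(x).\qedhere
\]
\end{proof}

The error parameter $\eta$ in the next lemma is needed only for
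Corollary~\ref{cor:ptas}.

\begin{lemma}[Over- and under-damping]\label{lem:damping}
Let $\kappa$ be a damping rate with moments $\rho,w,h$, and let $\eta\ge0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\kappa\ge Jw/\rho-\eta$ on $[0,H]$, then
$h_t\le2e^{\eta H}\rho_t$ and $p_t\ge\frac12e^{-\eta H}\rho_t$ on $[0,H]$.
\item If $\kappa\le Jw/\rho+\eta$ on $[0,H]$, then
$p_t\le2e^{2\eta H}\rho_t$ on $[0,H]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), put $g_t=2e^{\eta t}\rho_t-h_t$. Then $g_0=1$, and \eqref{eq:rho} and
\eqref{eq:h} give
\begin{equation}\label{eq:g}
 \partial_tg_t=\cL^*g_t-2\kappa_tg_t
 +2\bigl(e^{\eta t}(\kappa_t+\eta)\rho_t-Jw_t\bigr).
\end{equation}
The last term is nonnegative, and the homogeneous equation preserves
positivity. Hence $g_t\ge0$. Since $m_t(x)$ vanishes unless $x\in\xi_t$,
Cauchy's inequality gives $p_t(x)\ge\rho_t(x)^2/h_t(x)$. This proves (i).

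For (ii), put $u_t=e^{\eta(H+t)}\rho_t$ and $v_t=e^{2\eta H}w_t$. Then
$u_0\ge1$, and $v_t(x,y)\le u_t(x)u_t(y)$ by \eqref{eq:neg}. Also
$\partial_tv_t\le\cK v_t$, because $\kappa,w\ge0$. Finally,
\[
 \partial_tu_t-\cL^*u_t=e^{\eta(H+t)}(\eta-\kappa_t)\rho_t
 \ge-e^{\eta(H+t)}Jw_t\ge-Jv_t .
\]
Lemma~\ref{lem:upper} now gives (ii).
\end{proof}

\section{Proofs of the two-walk bounds}\label{sec:proof-main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Lemma~\ref{lem:exist} and Lemma~\ref{lem:damping} with
$\eta=0$. The latter also gives $h_t\le2\rho_t$.

Put $R(t)=\rho_t(V)$ and $W(t)=\sum_{x,y}w_t(x,y)$. Since
$W(t)=\E[m_t(V)^2]-h_t(V)$, Jensen's inequality and \eqref{eq:neg} give
\begin{equation}\label{eq:RW}
 R(t)^2-2R(t)\le W(t)\le R(t)^2 .
\end{equation}
Let $\beta(s)=\max_{x,y}\Pbb_{x,y}(\meet>s)$. This function is
submultiplicative, and Markov's inequality gives $\beta(e\tmeet)\le1/e$. Hence
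$\beta(u\tmeet)\le e^{1-u/e}$ for $u\ge0$. Since $\partial_tw_t\le\cK w_t$,
comparison with two independent walks killed on meeting yields
\begin{equation}\label{eq:Wdecay}
 W(t+u\tmeet)\le\beta(u\tmeet)W(t)\le e^{1-u/e}W(t).
\end{equation}
In particular $W(t)\to0$. By \eqref{eq:RW}, $\limsup_{t\to\infty}R(t)\le2$, so
$\tpair$ is finite.

\emph{Upper deviation.}
By part (i), $\E|\xi_{\tpair}|\le6$. Choose one particle of $\xi_{\tpair}$. The
remaining coalescence time is the maximum of its meeting times with the other
particles, and is at most their sum. Therefore
\begin{equation}\label{eq:updev}
 \E(\coal-\tpair)_+\le\bigl(\E|\xi_{\tpair}|-1\bigr)\tmeet\le5\tmeet .
\end{equation}

\emph{Lower deviation.}
Suppose that $u>0$ and $t=\tpair-u\tmeet\ge0$. Then $\tpair>0$, so
$R(\tpair)=3$, and \eqref{eq:RW} gives $W(\tpair)\ge3$. By \eqref{eq:RW} and
\eqref{eq:Wdecay},
\[
 R(t)^2\ge W(t)\ge3e^{u/e-1}\ge e^{u/e}.
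\]
Part (i) gives $\E|\xi_t|\ge R(t)/2$. It follows from \eqref{eq:void} that
\[
 \Pbb(\coal\le\tpair-u\tmeet)\le2\exp\bigl(-\tfrac14e^{u/(2e)}\bigr).
\]
This bound is trivial when $\tpair-u\tmeet<0$. Integrate over $u$, substitute
$y=e^{u/(2e)}$, and split the integral at $y=4$:
\begin{equation}\label{eq:lowdev}
 \frac{\E(\tpair-\coal)_+}{\tmeet}
 \le2e\int_1^\infty\min\{1,2e^{-y/4}\}\frac{dy}y
 \le2e\Bigl(\log4+\frac2e\Bigr)<12 .
\end{equation}

Adding the two deviations proves (ii). The upper bound in (iii) follows from
\eqref{eq:updev}. For the lower bound, \eqref{eq:lowdev} and
$\tmeet\le\E\coal$ give $\tpair+\tmeet\le\E\coal+13\tmeet\le14\E\coal$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:voter}]
By duality, the set of initial opinions present at time $t$ has the law of
$\xi_t$. Hence $\cons$ has the law of $\coal$. The three assertions follow,
in order, from parts (i), (iii) and (ii) of Theorem~\ref{thm:main}.
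\end{proof}

\paragraph{Transitive chains.}
If the chain is transitive, the pair equations can be solved explicitly. By
uniqueness, $\rho_t$ and $\kappa_t$ are constant in space, so
$\rho_t=\exp(-\int_0^t\kappa_s\,ds)$. Equation \eqref{eq:g} gives
$2\rho_t-h_t=\rho_t^2$, while \eqref{eq:mass} gives
$h_t=\rho_t^2\sum_y\Pbb_{x,y}(\meet\le t)$. Thus
\[
 \rho_t=\frac2{1+\sum_y\Pbb_{x,y}(\meet\le t)} .
\]
As $t\to\infty$ we have $p_t(x)/\rho_t\to(n+1)/(2n)$. The constant $1/2$ in
Theorem~\ref{thm:main}(i) therefore cannot be increased.

\section{Uniform tail estimates for the mass}\label{sec:tails}

Call a damping rate \emph{balanced on $[0,H]$} if
\[
 h_t(x)\le3\rho_t(x)\quad\text{and}\quad p_t(x)\le3\rho_t(x)
 \qquad(t\le H,\ x\in V).
\]
Since $2e^{2/5}<3$, Lemma~\ref{lem:damping} shows that this holds whenever
\begin{equation}\label{eq:approx}
 \Bigl|\kappa_t(x)-\frac{Jw_t(x)}{\rho_t(x)}\Bigr|\le\frac1{5H}
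 \qquad(t\le H,\ x\in V).
\end{equation}
In particular, the rate \eqref{eq:kappa} is balanced on every interval.
Throughout this section $\kappa$ is balanced on $[0,H]$, and all times lie in
$[0,H]$. From $\rho_t^2\le p_th_t$ we get $\rho_t\le3p_t\le3$. Together with
\eqref{eq:void}, this gives
\begin{equation}\label{eq:pB}
 p_t(B)\ge1-e^{-\rho_t(B)/3}\ge\tfrac14\min\{1,\rho_t(B)\}.
\end{equation}

\begin{lemma}[Upper tail]\label{lem:uppertail}
For all $t$ and $B$, we have $\E e^{m_t(B)/25}\le e^{2\rho_t(B)/25}$.
\end{lemma}

\begin{proof}
Let $\phi(z)=e^z-1-z$. For $\theta>0$ put
\[
 A(\theta)=\sup_{t\le H,\ x\in V}\frac{\E\phi(\theta m_t(x))}{\theta^2\rho_t(x)} .
\]
The masses are at most $n$, and $\rho$ is bounded away from zero on $[0,H]$.
Hence $\theta A(\theta)$ is continuous and tends to zero as
$\theta\downarrow0$. We will show that
\begin{equation}\label{eq:boot}
 \theta\le\tfrac1{25}\ \text{ and }\ \theta A(\theta)\le1
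 \quad\Longrightarrow\quad A(\theta)\le24 .
\end{equation}

Write $A=A(\theta)$. Convexity gives $\phi(cz)\le c\phi(z)$ for $c\in[0,1]$.
So \eqref{eq:neg} implies that, for all $s\le H$ and $a:V\to[0,1]$,
\begin{equation}\label{eq:mgf}
 \E e^{\theta\langle a,m_s\rangle}
 \le\exp\bigl((\theta+\theta^2A)\langle a,\rho_s\rangle\bigr).
\end{equation}
Fix $t$ and $x$, and run the weighted dual from $a_0=\one_{\{x\}}$. The
martingale
\[
 M_r=\langle a_r,\rho_{t-r}\rangle=\E[m_t(x)\mid\cF_r]
\]
satisfies $M_0\le3$ and has jumps of size at most $3$. Let
$\sigma=t\wedge\inf\{r:M_r\ge6\}$, so that $M_\sigma\le9$.

Assume the hypotheses of \eqref{eq:boot}. If $M_\sigma\ge6$, then
\eqref{eq:doob} and \eqref{eq:mgf} give
\[
 \E[\phi(\theta m_t(x))\mid\cF_\sigma]
 \le\theta^2AM_\sigma+\phi(2\theta M_\sigma)
 \le\Bigl(\frac A6+4\Bigr)\theta^2M_\sigma^2 .
\]
Here we used $2\theta M_\sigma\le1$ and $\phi(z)\le z^2$ on $[0,1]$. If
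$M_\sigma<6$, then $\sigma=t$ and $m_t(x)=M_\sigma$, so the final bound holds in
that case too. Since $\E M_\sigma^2\le h_t(x)\le3\rho_t(x)$, we obtain
$A\le A/2+12$. This proves \eqref{eq:boot}.

Thus $\theta A(\theta)$ takes no value in $(24/25,1]$ for $\theta\le1/25$. By
continuity, it is at most one at $\theta=1/25$. Apply \eqref{eq:mgf} with this
$\theta$ and $a=\one_B$.
\end{proof}

A particle could lose most of its mass by spending a long time where the
damping is strong, without merging. The next lemma shows that this is uniformly
unlikely.

\begin{lemma}[Lower tail]\label{lem:lowertail}
For all $t$, $B$ and $K\ge1$,
\[
 \Pbb\bigl(0<m_t(B)\le e^{-16K^2}\bigr)\le48e^{-K/6}\,p_t(B).
\]
\end{lemma}

\begin{proof}
Put $\delta=e^{-16K^2}$ and $\alpha=1/(96K)$, so that
$\delta^{-\alpha}=e^{K/6}$. Define
\[
 G_t(B)=\E\bigl[(m_t(B)+\delta)^{-\alpha}\one_{\{m_t(B)>0\}}\bigr],\qquad
 D=\sup_{t\le H,\ x\in V}\frac{G_t(\{x\})}{\rho_t(x)}<\infty .
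\]

We first bound $G$ on large sets. We have
\[
 \E e^{-m_t(x)/3}\le1-\frac{\rho_t(x)}3+\frac{h_t(x)}{18}\le e^{-\rho_t(x)/6}.
\]
By \eqref{eq:neg} and Markov's inequality,
$\Pbb(m_t(B)\le1)\le2e^{-\rho_t(B)/6}$. It follows that
\begin{equation}\label{eq:Gbdry}
 G_t(B)\le3\qquad\text{if }\rho_t(B)\ge K\text{ or }t=0 ,
\end{equation}
where for $t=0$ we used $m_0\equiv1$.

Next we construct a subsolution. Write
$G_t(B)=\E(m_t(B)+\delta)^{-\alpha}-\delta^{-\alpha}(1-p_t(B))$, and recall
that $(\partial_t-\cG)p_t=0$. By \eqref{eq:forward},
\begin{align*}
 (\partial_t-\cG)G_t(B)
 &=\alpha\sum_{x\in B}\kappa_t(x)\,
   \E\bigl[m_t(x)(m_t(B)+\delta)^{-\alpha-1}\bigr]\\
 &\le\alpha\sum_{x\in B}\kappa_t(x)G_t(\{x\})
 \le\alpha D\sum_{x\in B}\kappa_t(x)\rho_t(x).
\end{align*}
The case $f(z)=z$ of \eqref{eq:forward} shows that the last sum equals
$-(\partial_t-\cG)\rho_t(B)$. Therefore
\begin{equation}\label{eq:sub}
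 (\partial_t-\cG)\bigl(G_t(B)+\alpha D\rho_t(B)\bigr)\le0 .
\end{equation}

Suppose that $\rho_t(B)<K$. Run the dual from $B$, and let
$\sigma=t\wedge\inf\{r:\rho_{t-r}(B_r)\ge K\}$. On
$\{B_\sigma\ne\emptyset\}$ we have
\[
 1\le\rho_{t-\sigma}(B_\sigma)\le K+3\le4K .
\]
The lower bound and \eqref{eq:pB} give
\[
 p_t(B)=\E p_{t-\sigma}(B_\sigma)\ge\tfrac14\Pbb(B_\sigma\ne\emptyset).
\]
Now apply Dynkin's formula to \eqref{eq:sub}, and use \eqref{eq:Gbdry}:
\[
 G_t(B)\le(3+4\alpha DK)\,\Pbb(B_\sigma\ne\emptyset)
 \le\Bigl(12+\frac D6\Bigr)p_t(B).
\]
The final bound also holds when $\rho_t(B)\ge K$, by \eqref{eq:Gbdry} and
\eqref{eq:pB}.

Taking $B=\{x\}$ and using $p_t\le3\rho_t$ gives $D\le36+D/2$. Hence $D\le72$,
and $G_t(B)\le24p_t(B)$ for all $t$ and $B$. Finally,
$\Pbb(0<m_t(B)\le\delta)\le(2\delta)^\alpha G_t(B)\le2e^{-K/6}G_t(B)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:k}}

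Define a rescaled Chebyshev polynomial $Q_k$ of degree $k$ by
\[
 Q_k(150k\sin^2\vartheta)=\frac{\sin((2k+1)\vartheta)}{(2k+1)\sin\vartheta}.
\]
It has rational coefficients, and $Q_k(0)=1$. Put
\[
 \eps_k=48\exp\Bigl(-\frac16\sqrt{\frac{\log k}{32}}\Bigr)
 +\frac{38}{\sqrt k}+8e^{-2k}.
\]

\begin{lemma}[Polynomial approximation of vacancy]\label{lem:poly}
Let $\kappa$ be balanced on $[0,H]$, and let $t\le H$ and $k\ge e^{32}$. If
$\rho_t(B)\le k$, then
\[
 0\le\E\bigl[Q_k(m_t(B))^2\bigr]-\bigl(1-p_t(B)\bigr)\le\eps_k\,p_t(B).
\]
\end{lemma}

\begin{proof}
Write $Z=m_t(B)$. The middle expression equals $\E[Q_k(Z)^2\one_{\{Z>0\}}]$.
The definition of $Q_k$ gives
\[
 Q_k(z)^2\le\min\Bigl\{1,\frac{38}{kz}\Bigr\}\qquad(0<z\le150k).
\]
By Lemma~\ref{lem:lowertail} with $K=\sqrt{(\log k)/32}$, the event
$\{0<Z\le k^{-1/2}\}$ contributes at most $48e^{-K/6}p_t(B)$. The event
$\{k^{-1/2}<Z\le150k\}$ contributes at most $38k^{-1/2}p_t(B)$.

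All $k$ roots of $Q_k$ lie in $(0,150k)$, and its leading coefficient has
absolute value $(4/(150k))^k/(2k+1)$. Using $\log y\le y/e$, we get for
$z>150k$ that
\[
 Q_k(z)^2\le\Bigl(\frac{4z}{150k}\Bigr)^{2k}\le e^{z/50}
 \le2e^{-3k}\bigl(e^{z/25}-1\bigr).
\]
Since $\rho_t(B)\le k$, Lemma~\ref{lem:uppertail} and \eqref{eq:pB} give
\[
 \E e^{Z/25}-1\le e^{2\rho_t(B)/25}-1\le e^k\min\{1,\rho_t(B)\}\le4e^kp_t(B).
\]
So the event $\{Z>150k\}$ contributes at most $8e^{-2k}p_t(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
Use the damping rate \eqref{eq:kappa}, and let $Z=m_t(B)$. By
Lemma~\ref{lem:moments}, $\mu_t(B^j)=\E Z^j$. Hence
\[
 1-p_t^{(k)}(B)=\min\bigl\{\E[Q(Z)^2]:\deg Q\le k,\ Q(0)=1\bigr\}.
\]
The minimum lies between $\Pbb(Z=0)$ and $1$, so
$0\le p_t^{(k)}(B)\le p_t(B)$. After increasing $C$, we may therefore assume
that $k\ge e^{32}$.

If $\rho_t(B)\le k$, take $Q=Q_k$ and apply Lemma~\ref{lem:poly}. Otherwise
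take $Q(z)=1-z/\rho_t(B)$. By \eqref{eq:neg} and \eqref{eq:pB},
\[
 \E[Q(Z)^2]=\frac{\Var Z}{\rho_t(B)^2}\le\frac{h_t(B)}{\rho_t(B)^2}
 \le\frac3k\le\frac{12}k\,p_t(B)\le\eps_k\,p_t(B).
\]
In both cases $p_t^{(k)}(B)\ge(1-\eps_k)p_t(B)$.
\end{proof}

\section{Deterministic approximation: Proof of Corollary~\ref{cor:ptas}}

In this section the chain is simple random walk with jump rate one on a
connected graph with $n$ vertices. For reversible chains, $\tmeet$ is at most
the maximal expected hitting time \cite[Proposition~14.5]{af}. Here the latter
is at most $n^3$, by the commute-time identity. Also
$1/2\le\tmeet\le\E\coal\le(n-1)\tmeet$. Thus
\begin{equation}\label{eq:crude}
 \tfrac12\le\E\coal\le n^4 .
\end{equation}

We do not need numerical stability of the nonlinear pair equations, because any
balanced damping rate will serve.

\begin{lemma}[Computing a balanced rate]\label{lem:compute}
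Let $H,j,b$ be positive integers. In time polynomial in $n^j$, $H$ and $b$, one
can deterministically compute a piecewise constant damping rate that is
balanced on $[0,H]$, together with its moments $\mu_t$ of order at most $j$, to
accuracy $2^{-b}$, at the endpoints of its pieces. The pieces have a common
length $\Delta\le1/H$.
\end{lemma}

\begin{proof}
Put $\eta=1/(5H)$ and $\Delta=c\eta/n^4$, where $c$ is a small absolute
rational constant. At the left endpoint of each successive interval of length
$\Delta$, choose a nonnegative rational number within $\eta/2$ of the current
value of $Jw(x)/\rho(x)$. Use it as $\kappa(x)$ throughout that interval.

As long as \eqref{eq:approx} has held, the rate is balanced. The particle
started from a state drawn from the stationary law $\pi$ is at $x$ with
probability $\pi(x)$, so $p_t(x)\ge\pi(x)\ge n^{-2}$. Hence
\[
 \frac1{3n^2}\le\rho\le3,\qquad w\le9,\qquad
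 \frac{Jw}\rho\le3n,\qquad\kappa\le4n ,
\]
where we used \eqref{eq:neg}. The time derivatives of $\rho$ and $w$ are then
$O(n)$, and that of $Jw/\rho$ is $O(n^4)$. For small $c$, this ratio changes by
at most $\eta/4$ within one interval. By continuity, \eqref{eq:approx} cannot
fail before time $H$.

On each interval, \eqref{eq:mu} is a linear system with constant rational
coefficients of size $O(jn)$. Its propagator is substochastic, so numerical
errors in $\ell^1$ accumulate only additively. There are polynomially many
intervals. Truncated Taylor series with polynomially many terms and bits
therefore give the required moments, including those used to choose $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ptas}]
Fix a rational $\gamma\in(0,1/36]$, to be chosen in terms of $\eps$. Put
\[
 L=\lceil\log_2(1/\gamma)\rceil,\qquad
 H=\max\{5Ln^4,\lceil1/\gamma\rceil\}.
\]
Choose $k\ge e^{32}$ with $\eps_k\le\gamma^2$ and $2e^{-k/12}\le\gamma$. Apply
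Lemma~\ref{lem:compute} with $j=2k$, and note that $\Delta\le\gamma$.

We first estimate $S(t)=\Pbb(\coal>t)$ at each grid time $t\le H$. Let
$\mathbf B$ contain each vertex independently with probability $1-\gamma$,
independently of the walks. Then $\Pbb(m_t(\mathbf B)=0)=\E\gamma^{|\xi_t|}$,
so
\[
 0\le\gamma^{-1}\Pbb(m_t(\mathbf B)=0)-\Pbb(\coal\le t)\le\gamma .
\]
If $\rho_t(V)\le k$, then Lemma~\ref{lem:poly} applies to every value of
$\mathbf B$. In that case $\gamma^{-1}\E[Q_k(m_t(\mathbf B))^2]$ is within
$2\gamma$ of $\Pbb(\coal\le t)$. This expectation can be computed in polynomial
time from
\[
 \E\bigl[m_t(\mathbf B)^j\bigr]
 =\sum_{\mathbf x\in V^j}(1-\gamma)^{|\{x_1,\dots,x_j\}|}\mu_t(\mathbf x),
 \qquad j\le2k .
\]
If $\rho_t(V)\ge k/2$, then $\E|\xi_t|\ge k/6$, and \eqref{eq:void} gives
$\Pbb(\coal\le t)\le\gamma$. The two cases overlap, so finite precision
suffices to select a valid one. We thus obtain estimates $\widehat S(t)$ with
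$|\widehat S(t)-S(t)|\le3\gamma\le1/12$.

Let $t_0$ be the first grid time with $\widehat S(t_0)\le1/3$. At any grid time
beyond $4\E\coal$, Markov's inequality gives $S\le1/4$. By \eqref{eq:crude},
$t_0$ therefore exists and satisfies
\[
 t_0\le4\E\coal+\Delta\le5\E\coal,\qquad Lt_0\le H,\qquad S(t_0)\le\tfrac12 .
\]
The function $S$ is nonincreasing. It is also submultiplicative, because
removing particles cannot delay coalescence in the graphical construction.
Hence $\int_{Lt_0}^\infty S(t)\,dt\le2^{1-L}t_0$.

Output the Riemann sum of $\widehat S$ over the grid in $[0,Lt_0)$. It differs
from $\E\coal=\int_0^\infty S(t)\,dt$ by at most
\[
 \Delta+3\gamma Lt_0+2^{1-L}t_0\le(15L+12)\gamma\,\E\coal .
\]
The factor $(15L+12)\gamma$ tends to zero with $\gamma$. Choosing $\gamma$
small enough in terms of $\eps$ completes the proof.
\end{proof}

\end{document}
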